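\documentclass[11pt, a4paper, leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{setup}[thm]{Setup}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Cdiff}{\CC_{\mathrm{diff}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Sb}{\mathcal{S}}
\newcommand{\Ef}{\mathcal{E}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Com}{\operatorname{Com}}

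\begin{document}

\title[Inverse Hamiltonian reductions at every level]{Inverse Hamiltonian reductions of affine W-superalgebras at every level via gauge transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the inverse Hamiltonian reduction conjecture for $\g=\gl(m|n)$ at every level $\kappa$. If an even nilpotent element $f$ lies in the closure of the orbit of another one, $\tilde f$, then $\WW^\kappa(\g,f)$ embeds into the tensor product of $\WW^\kappa(\g,\tilde f)$ and a free field algebra, by a sequence of localizations. The embedding descends to the simple quotients whenever the reduction of the simple affine vertex superalgebra by $\tilde f$ is nonzero. In the other direction, $\WW^\kappa(\g,\tilde f)$ is an iterated BRST reduction of $\WW^\kappa(\g,f)$. We also prove the conjecture of Creutzig, Fasquel, Linshaw and Nakatsuka that every W-algebra of type A is obtained by successive reductions of hook type. For the other basic Lie superalgebras, we construct inverse reductions under a condition on the centralizer of $f$.
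\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

The affine W-superalgebra $\WW^\kappa(\g,f)$ of a Lie superalgebra $\g$ and an even nilpotent element $f$ is obtained from the affine vertex superalgebra $V^\kappa(\g)$ by the quantum Drinfeld-Sokolov reduction (\cite{FF,KRW}). In 1994, Semikhatov (\cite{Se}) observed that for $\sll_2$ this reduction can be undone. There is an embedding
\begin{equation}\label{Eqn:sl2}
V^k(\sll_2)\hookrightarrow \WW^k(\sll_2,f)\otimes \Pi ,
\end{equation}
where $\WW^k(\sll_2,f)$ is the Virasoro algebra and $\Pi$ is a $\beta\gamma$-system with one generator inverted. Adamovi\'c (\cite{Ad}) determined when (\ref{Eqn:sl2}) passes to the simple quotients, and used it to construct relaxed and logarithmic modules at admissible levels. Such embeddings are called {\it inverse Hamiltonian reductions}. They have become a principal tool in the representation theory of non-rational W-algebras.

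\vskip 2mm

Let $\g$ be of type A and let $\WW^\kappa(\mu)$ be the W-algebra of a nilpotent element of Jordan type $\mu$. Three statements have been conjectured about the relations between these algebras (see \cite{CFLN,FFFN}, and \cite{MR,Mo} for the origins of the second one):
\begin{enumerate}[(I)]
\item if $\mu\le\nu$ in the dominance order, then $\WW^\kappa(\mu)$ embeds into the tensor product of $\WW^\kappa(\nu)$ and free fields, whose number is the difference of the dimensions of the two orbits;
\item if $\mu\le \nu$, then $\WW^\kappa(\nu)$ is obtained from $\WW^\kappa(\mu)$ by further BRST reductions;
\item $\WW^\kappa(\mu)$ is obtained from $V^\kappa(\g)$ by reductions of hook type, one for each row of $\mu$ (\cite[Conjecture A]{CFLN}).
\end{enumerate}

Statement (I) was proved by explicit computations and free field realizations for $\sll_3$ (\cite{ACG,AKR}), for hook partitions (\cite{Fe1,Fe2}), for $\sll_4$ (\cite{FFFN}) and for some other families (\cite{FKN}). To our knowledge, the strongest result is that of Butson and Nair (\cite{BN}), who proved (I) for all partitions of $n$ and $\g=\gl_n$ at {\it generic} level, using deformation quantization. This leaves out the admissible levels and the simple quotients, where most of the applications lie, as well as the critical level and Lie superalgebras. Genra and Juillard (\cite{GJ}) proved (II) for pairs of nilpotent elements with suitably compatible good gradings. Statement (III) was verified in small ranks in \cite{CFLN}.

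\vskip 2mm

Part of our argument has an analogue in Suh's construction of classical W-superalgebras (\cite{Suh}). There, the currents are collected into an {\it even} universal Lax operator, and one applies gauge transformations $e^{\ad (x\otimes r)}$ whose parameter $r$ lies in a supercommutative differential superalgebra and has the parity of $x$. The invariants are then found by fixing the gauge. Transformations of the same form act on {\it quantum} BRST complexes, provided that the parameter is an auxiliary free field. They are automorphisms of vertex superalgebras at any level. A unipotent gauge transformation allows us to exchange one constraint for another (Lemma \ref{Lem:fix}). A gauge transformation with values in a torus turns a constraint $E=y$, where $y$ is an invertible free field, into the Drinfeld-Sokolov constraint $E=1$ (Proposition \ref{Prop:cross}).

\vskip 2mm

In this way, we prove (I), (II) and (III) for $\gl(m|n)$ at every level (see Theorems \ref{Thm:main}, \ref{Thm:stages} and \ref{Thm:hook}). More precisely, if $\nu$ is obtained from $\mu$ by moving one box, then there is a field $\EE$ such that
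\[
\WW^\kappa(\mu)[\EE^{-1}]\ \simeq\ \WW^\kappa(\nu)\otimes \Sb^{\otimes a}\otimes\Ef^{\otimes b}\otimes\Pi ,
\]
where $\Sb$ and $\Ef$ are the $\beta\gamma$-system and the $bc$-system. The same holds for the reductions of any vertex superalgebra with an integrable action of currents, and this gives the embeddings of simple quotients. For instance, every simple affine vertex algebra of $\sll_n$ at an admissible level embeds into the tensor product of the corresponding rational W-algebra and free fields (Example \ref{Ex:adm}).

These results are deduced from Theorem \ref{Thm:general}, which constructs an inverse reduction for any basic Lie superalgebra under a condition on the centralizer of $f$. Outside type A this condition covers only some pairs of orbits (see Example \ref{Ex:osp}), and we make no claim about the others.

\vskip 2mm

Several other ingredients have earlier sources. The view of an inverse reduction as a localization is taken from \cite{BN}. The independence of a W-algebra of the choices of a Lagrangian subspace and of a good grading is due to \cite{GG,BG} in the finite case and to \cite{AKM} in the affine case (see also \cite{GJ}). The exchange of constraints is a vertex algebra form of the root exchange in the theory of automorphic forms (\cite{GRS}). The device of deforming a grading until a new character can be switched on comes from the work of Gomez, Gourevitch and Sahi on Whittaker models (\cite{GGS}).

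\section{Affine W-superalgebras}

In this section, we fix notation and recall the results that we use. For vertex superalgebras we refer to \cite{K}, and for BRST complexes to \cite{KRW,KW}.

\subsection{Free fields}\

We write $[a_\lambda b]=\sum_{n\ge0}\frac{\lambda^n}{n!}a_{(n)}b$ and $ab=a_{(-1)}b$. The commutant $\Com(K)$ of a subset $K$ consists of the elements whose $\lambda$-brackets with $K$ vanish. The symbol $\Cdiff[\,\cdot\,]$ denotes a superalgebra of differential polynomials. Subspaces and ideals are $\ZZ/2\ZZ$-graded, and the dimension of a superspace is the pair of its even and odd dimensions.

\begin{defn} Let $A$ be a vertex superalgebra.
\begin{enumerate}
\item An element $a\in A$ is {\it tame} if each $a_{(n)}$, $n\geq 0$, is locally nilpotent on $A$.
\item A homomorphism $\iota:A\to A'$ is a {\it localization at} an even element $E\in A$ if $E_{(-1)}$ is bijective on $A'$ and locally nilpotent on the kernel and the cokernel of $\iota$. Equivalently, $A'=\CC[E_{(-1)}^{\pm1}]\otimes_{\CC[E_{(-1)}]}A$.
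\end{enumerate}
\end{defn}

A {\it symplectic superspace} is a finite dimensional superspace $P$ with a nondegenerate even skew-supersymmetric form $\langle\, ,\,\rangle$. The vertex superalgebra $F(P)$ is freely generated by elements $\Phi_v$, linear in $v\in P$, with $[\Phi_{v\,\lambda}\Phi_w]=\langle v,w\rangle$. It depends only on $\dim P$. We put $\Ef=F(\CC^{0|2})$ and $\Sb=F(\CC^{2|0})$, and we denote the generators of $\Sb$ by $\beta,\gamma$, with $[\beta_\lambda\gamma]=1$.

If all $\Phi_v$ are given weight $\frac12$, the weight spaces of $F(P)$ are finite dimensional. Hence the $\Phi_v$ are tame, and a quadratic element is tame as soon as its $0$-th product is nilpotent on the generators. We recall the Stone-von Neumann theorem (cf.\ \cite[\S1.7]{FLM}, \cite[\S3.6]{K}).

\begin{lem}\label{Lem:SvN}
Suppose $F(P)$ is a subalgebra of $A$, and $\Phi_v$ is tame in $A$ for all $v$ in a basis of $P_{\bar0}$. Then $A=F(P)\otimes\Com(F(P))$.
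\end{lem}

The half-lattice vertex algebra $\Pi$, or the algebra of chiral differential operators on $\CC^\times$, is generated by the commutative algebra $\Cdiff[y^{\pm1}]$ and an even element $p$, subject to
\[ [p_\lambda y]=y,\qquad [p_\lambda p]=0 .\]
There is an embedding $\Sb\to\Pi$ with $\beta\mapsto y$, and it is a localization at $\beta$ (\cite{FMS,MSV}). For $N\geq1$, let $\Pi^{(N)}$ be the subalgebra fixed by $y\mapsto e^{2\pi i/N}y$, $p\mapsto p$. It is generated by $y^{\pm N}$ and $p/N$, so it is isomorphic to $\Pi$. Thus we have a localization
\begin{equation}\label{Eqn:FMS}
\Sb\to\Pi^{(N)},\qquad \beta\mapsto y^N .
\end{equation}

\subsection{BRST complexes}\

\begin{setup}\label{Setup}
Let $\g$ be a simple Lie algebra, a basic simple Lie superalgebra or $\gl(m|n)$, with a nondegenerate even supersymmetric invariant form $(\,|\,)$. Let $G$ be a connected reductive group with Lie algebra $\g_{\bar 0}$ to which the adjoint action on $\g$ integrates. For $\gl(m|n)$ we take the supertrace form and $G=GL_m\times GL_n$. A level is any even supersymmetric invariant form $\kappa$ on $\g$.
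\end{setup}

We regard cocharacters of $G$ as elements of $\g_{\bar0}$, and call their rational multiples {\it rational}. For a rational element $S$, we denote by $\g^S_j$ the eigenspaces of $\ad S$, and by $\g^S_{>j}$, $\g^S_{\ge j}$ their obvious sums.

\begin{defn}
A {\it $\g$-algebra} is a $\ZZ$-graded vertex superalgebra $V$ with an odd derivation $d_V$ of degree $1$ and square zero, together with a homomorphism from $V^\kappa(\g)$ to the cocycles of degree $0$. We require that the action of $\g_{\bar0}[t]$, where $at^n$ acts by $a_{(n)}$, integrates to an algebraic action of $G[[t]]$.
\end{defn}

The main examples are $V^\kappa(\g)$ and its quotients, placed in degree $0$. A nonzero $d_V$ is needed only in the proof of Theorem \ref{Thm:hook}. Integrability implies that even elements of $\g^S_{>0}$ are tame in $V$. It also implies that, for a cocharacter $J$, the operator $J_{(0)}$ is diagonalizable with integer eigenvalues and the $J_{(n)}$, $n\ge1$, are locally nilpotent.

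\begin{defn}\label{Def:datum}
A {\it datum} $(\uu,\chi,P,\pi)$ consists of a subalgebra $\uu$ of some $\g^S_{>0}$, an even functional $\chi\in\uu^*$, a symplectic superspace $P$ and an even linear map $\pi:\uu\to P$ such that
\[ \pi([u,v])=0,\qquad \langle\pi u,\pi v\rangle=\chi([u,v])\qquad\text{for } u,v\in\uu .\]
A pair $(\uu,\chi)$ is {\it admissible} if $[\uu,\uu]$ lies in the radical $\rr$ of the form $\chi([\,,\,])$. We regard it as the datum with $P=\uu/\rr$ and $\pi$ the projection.
\end{defn}

For a datum, $\kappa$ vanishes on $\uu$, and the elements $u+\chi(u)+\Phi_{\pi u}$ of $V\otimes F(P)$ are currents of level zero for the nilpotent Lie superalgebra $\uu$. We form their usual BRST complex. Let $\{u_\alpha\}$ be a basis of $\uu$. The ghost algebra $\Lambda(\uu)$ is generated by elements $b_u$, $u\in\uu$, of degree $-1$ and $c^\alpha$ of degree $1$, with reversed parities and $[b_{u_\alpha\,\lambda}\,c^{\alpha'}]=\delta_{\alpha\alpha'}$. The complex is $V\otimes F(P)\otimes\Lambda(\uu)$, with the differential $d=d_V+Q_{(0)}$, where
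\begin{equation}\label{Eqn:Q}
\textstyle Q=\sum_\alpha c^\alpha\big(u_\alpha+\chi(u_\alpha)+\Phi_{\pi u_\alpha}\big)-\frac12\sum_{\alpha,\alpha'}c^\alpha c^{\alpha'} b_{[u_\alpha,u_{\alpha'}]} .
\end{equation}
When $\uu$ has odd elements, signs are inserted in (\ref{Eqn:Q}) as in \cite{KRW}. We will not need their values. We have the standard identities
\begin{equation}\label{Eqn:db}
db_u=\pm\big(u+\chi(u)+\Phi_{\pi u}+u^{\mathrm{gh}}\big),\qquad [db_{u\,\lambda}\,b_v]=\pm b_{[u,v]} .
\end{equation}
Here, for $a$ normalizing $\uu$, the quadratic element $a^{\mathrm{gh}}\in\Lambda(\uu)$ implements the action of $\ad a$ on the ghosts.

The cohomology of the complex is a $\ZZ$-graded vertex superalgebra. For an admissible pair, we denote the complex by $C(\uu,\chi;V)$ and its cohomology by $H(\uu,\chi;V)$, or by $H(\uu,\chi)$ when $V$ is fixed.

\begin{lem}[cf.\ \cite{KW}]\label{Lem:current}
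Let $(\uu,\chi)$ be admissible, with $\uu\subset\g^S_{>0}$ stable under $\ad S$. Let $a\in\g^S_0$ satisfy $[a,\uu]\subset\ker\chi\subset \uu$. Put $\hat a=a+a^{\mathrm{ne}}+a^{\mathrm{gh}}$, where the quadratic element $a^{\mathrm{ne}}\in F(\uu/\rr)$ implements $\ad a$. Then $[\hat a_\lambda Q]=0$.
\end{lem}

\begin{proof}
We may take $V=V^\kappa(\g)$. We have $\hat a_{(0)}Q=0$, since $\ad a$ preserves the bracket and $\chi$. Give weight $1$ to the currents and weight $\frac12$ to all other generators. Then $\hat a_{(n)}$ lowers the weight by $n$ and preserves the ghost degree. Hence $\hat a_{(n)}Q=0$ for $n\geq2$, and $\hat a_{(1)}Q$ is a linear combination of the $c^\alpha$ to which only the terms $c^\alpha u_\alpha$ and $ccb$ contribute. These terms have $S$-degree zero, while the $c^\alpha$ have negative $S$-degree. So $\hat a_{(1)}Q=0$.
\end{proof}

Let $(e,h,f)$ be an even $\sll_2$-triple, possibly zero, let $\g^f=\ker\ad f$, and put $\chi_f=(f|\,\cdot\,)$. The Drinfeld-Sokolov reduction of $V$ and the W-superalgebra are
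\[ H_f(V)=H\big(\g^{h/2}_{\geq1/2},\chi_f;V\big),\qquad \WW^\kappa(\g,f)=H_f(V^\kappa(\g)).\]

Let $Z$ be a rational element commuting with the triple, and let $\g(i,j)$ be the joint eigenspaces of $\ad\frac h2$ and $\ad Z$. The centralizer $\g^f$ is bigraded and lies in the part $i\le0$. For $a\in\g(i,j)$, we give $a$, $b_a$ and $\Phi_{\pi a}$ the {\it conformal weight} $1-i$ and the {\it charge} $j$. The dual ghost has conformal weight $i$ and charge $-j$, and $\partial$ raises the conformal weight by $1$. If $\uu$ is bigraded, the differential of $C(\uu,\chi_f;V^\kappa(\g))$ preserves both gradings.

\begin{thm}[{\cite[Theorem 4.1]{KW}}]\label{Thm:KW}
The algebra $\WW^\kappa(\g,f)$ is concentrated in degree $0$. It is freely generated by elements $W_a$, where $a$ runs over a homogeneous basis of $\g^f$ and $W_a$ has the parity, conformal weight and charge of $a$.
\end{thm}

The theorem is stated in \cite{KW} for simple $\g$, and its proof applies equally to $\gl(m|n)$.

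\section{Gauge transformations of BRST complexes}

In this section, we construct isomorphisms between the cohomologies of different data. A $\g$-algebra $V$ is fixed.

\subsection{Lax operators and gauge transformations}\

Let $D$ be a supercommutative differential superalgebra, and let $r\in D$ and $x\in V$ have the same parity. Then $(rx)_{(0)}$ is an even derivation of the vertex superalgebra $D\otimes V$, and
\begin{equation}\label{Eqn:gauge}
\textstyle (rx)_{(0)}v=\sum_{n\geq0}\frac{\partial^nr}{n!}\,x_{(n)}v\qquad\text{for } v\in V .
\end{equation}
Suppose $x,a\in\g$ and $\kappa=k(\,|\,)$. Then (\ref{Eqn:gauge}) reads $(rx)_{(0)}a=r[x,a]+k(x|a)\partial r$. Up to sign, this is the $a$-component of $[x\otimes r,\mathcal L]$ computed in \cite[Section 3]{Suh}, where
\[\textstyle \mathcal L=k\partial+\sum_i q_i\otimes q^i \]
is the universal Lax operator attached to dual bases of $\g$. So the exponential of (\ref{Eqn:gauge}) is an even gauge transformation of $\mathcal L$, and it is also an automorphism of the quantum algebra. The next proposition treats the parameter $r=\log y$. On $A$, the resulting operator is Li's $\Delta$-operator (\cite{Li}) with fields as coefficients.

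\begin{prop}\label{Prop:torus}
Let $A$ be a vertex superalgebra and let $J\in A$ be even, with $[J_\lambda J]=k\lambda$. Suppose $J_{(0)}$ is diagonalizable with integer eigenvalues and the $J_{(n)}$, $n\geq1$, are locally nilpotent. Put $\ell=y^{-1}\partial y$. Then $A\otimes\Pi$ has an automorphism $\Gamma$ such that
\begin{equation}\label{Eqn:Gamma}
\begin{gathered}
\textstyle \Gamma(y)=y,\qquad \Gamma(p)=p-J-\frac k2\ell,\\
\textstyle \Gamma(a)=\exp\Big(\sum_{n\geq1}\frac{\partial^{n-1}\ell}{n!}J_{(n)}\Big)\,y^{J_{(0)}}a\qquad\text{for } a\in A .
\end{gathered}
\end{equation}
It commutes with every derivation of $A$ which kills $J$.
\end{prop}

\begin{proof}
Let $s$ be a formal variable. The assignment $y\mapsto e^{s\gamma}$, $p\mapsto \beta/s$ embeds $A\otimes\Pi$ into $(A\otimes\Sb)((s))$, compatibly with all $n$-th products, and it sends $\ell$ to $s\partial\gamma$. The operator $\delta=(\gamma J)_{(0)}$ is a derivation, so $e^{\pm s\delta}$ preserve all $n$-th products. We have $\delta\gamma=0$, $\delta\beta=-J$ and $\delta J=k\partial\gamma$. On $A\otimes\Cdiff[\gamma]$, the operator $\delta$ is given by (\ref{Eqn:gauge}), and the $J_{(n)}$, $n\geq 0$, commute. Hence $e^{s\delta}$ is given by (\ref{Eqn:Gamma}) on the generators of $A\otimes\Pi$, and maps them into $A\otimes\Pi$. The same holds for $e^{-s\delta}$, with $-J$ in place of $J$. So $e^{s\delta}$ restricts to the required automorphism. A derivation which kills $J$ commutes with $\delta$.
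\end{proof}

\subsection{Gauge fixing}\

\begin{lem}\label{Lem:fix}
Let $(\uu,\chi,P,\pi)$ be a datum, and let $I\subset P$ be an isotropic subspace with $I\cap\pi(\uu)^\perp=0$. Put $\uu'=\pi^{-1}(I^\perp)$ and $P'=I^\perp/I$, and let $\pi':\uu'\to P'$ be induced by $\pi$. Then the data $(\uu,\chi,P,\pi)$ and $(\uu',\chi,P',\pi')$ have isomorphic cohomology vertex superalgebras.
\end{lem}

\begin{proof}
Let $0\neq w\in I$ be homogeneous. The hypothesis says that $I\to\uu^*$ is injective, and it is inherited by $I/\CC w$ after the reduction by $\CC w$. So we may assume $I=\CC w$. Choose a homogeneous $x\in\uu$ with $\langle\pi x,w\rangle=1$. Then $\uu=\uu'\oplus\CC x$ and $[\uu,\uu]\subset\uu'$. We identify $P'$ with the orthogonal complement of the plane spanned by $\pi x$ and $w$. Put
\[ \beta=\Phi_{\pi x},\qquad \gamma=\Phi_w,\qquad c=d\gamma .\]
Up to sign, $c$ is the ghost dual to $x$. Let $C$ and $C'$ be the two complexes. As vertex superalgebras, $C=C'\otimes K_0$, where $K_0$ is generated by $\gamma,c,b_x,\beta$.

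We claim that there is $B\in C$ of degree $-1$ such that:
\begin{enumerate}[(i)]
\item the only nonzero brackets among $\gamma,c,B,dB$ are those of $B$ with $c$ and of $dB$ with $\gamma$, and these are nonzero constants;
\item $C=K\otimes\Com(K)$, where $K$ is generated by $\gamma,c,B,dB$.
\end{enumerate}

Suppose first that $[x,x]=0$, and take $B=b_x$. By (\ref{Eqn:db}), $dB=\pm(\beta+X)$, where $X=x+\chi(x)+x^{\mathrm{gh}}$ lies in $C'$. We have $[\beta_\lambda\beta]=[X_\lambda X]=0$. The element $X$ is tame: if it is even this follows from integrability, and if it is odd its modes square to zero. The derivation $(\gamma X)_{(0)}$ kills $\gamma,c,b_x,X$ and sends $\beta$ to $\pm X$. By (\ref{Eqn:gauge}), it is locally nilpotent. For a suitable sign, the gauge transformation $\exp(\pm(\gamma X)_{(0)})$ is therefore an automorphism of $C$ which fixes $\gamma,c,b_x$ and sends $\beta$ to $\beta+X$. It maps $K_0$ onto $K$, and this proves (i) and (ii).

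Suppose now that $z=[x,x]\neq0$. Then $\gamma$ and $b_z$ are odd, $b_x$ and $c$ are even, $z\in\uu'$ and $[x,z]=0$. Let $\theta=[c_\lambda b_x]\in\CC^\times$. Applying $d$ to $[b_{x\,\lambda}\gamma]=0$ gives $[db_{x\,\lambda}\gamma]=\theta$. Put $B=b_x+\alpha\gamma b_z$ with $\alpha\in\CC$, so that $dB=db_x+\alpha\, cb_z-\alpha\,\gamma\, db_z$. By (\ref{Eqn:db}), $db_z$ commutes with $b_x$, $b_z$ and $\gamma$, and $db_x$ commutes with $b_z$. Hence
\[ [dB_\lambda B]=(\pm1+2\alpha\theta)\,b_z ,\]
and we choose $\alpha$ so that this vanishes. The brackets among $\gamma,c,B$ are clearly as in (i), and the remaining brackets of $dB$ are obtained by applying $d$. The even generators $c$ and $B$ are tame, since $\gamma b_z$ is a quadratic element acting nilpotently on the free fields. So (ii) follows from Lemma \ref{Lem:SvN}. This proves the claim.

Both $K$ and $\Com(K)$ are stable under $d$, and $K$ is a Koszul complex with cohomology $\CC$. By (ii), the inclusion $\Com(K)\subset C$ is a quasi-isomorphism. Put $D=\Cdiff[\gamma,c]$. Computing the commutant of $D$ in the two tensor decompositions of $C$, we get
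\[ \Com(K)\otimes D=\Com(D)=C'\otimes D .\]
Let $\mathcal I$ be the ideal of $\Com(D)$ generated by the central elements $\gamma$ and $c$. It is stable under $d$, and $\Com(K)\simeq \Com(D)/\mathcal I\simeq C'$. Finally, $b_x$ does not occur in $Q$, so $Q\in Q'\pm c\beta+\mathcal I$, where $Q'$ is the element (\ref{Eqn:Q}) of $C'$. Since $(c\beta)_{(0)}$ kills $C'$, the differential induced on $C'$ is $d_V+Q'_{(0)}$.
\end{proof}

\begin{prop}\label{Prop:exchange}
Let $(\uu,\chi)$ be admissible with radical $\rr$, and let $\rr\subset\uu'\subset\uu$ be a subspace. Put $L=\uu'/\rr\subset\uu/\rr$ and $M=L^\perp/(L\cap L^\perp)$. Then $(\uu',\chi)$ is admissible and
\[ H(\uu',\chi)\simeq H(\uu,\chi)\otimes F(M).\]
In particular, $H(\uu',\chi)\simeq H(\uu,\chi)$ if $L$ is coisotropic.
\end{prop}

\begin{proof}
Admissibility follows from $[\uu,\uu]\subset\rr\subset\uu'$. Give $M$ the negative of the induced form. Consider the datum on $\uu$ with $P=(\uu/\rr)\oplus M$, where $\pi$ is the projection to the first summand. Its cohomology is $H(\uu,\chi)\otimes F(M)$. The subspace $I=\{(v,\bar v)\,|\,v\in L^\perp\}$ satisfies the hypotheses of Lemma \ref{Lem:fix}, and $\pi^{-1}(I^\perp)=\uu'$. The map $L\to I^\perp/I$ has kernel $L\cap L^\perp$. It is surjective, since
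\[ \dim I^\perp/I=\dim\uu/\rr+\dim M-2\dim L^\perp=\dim L-\dim(L\cap L^\perp).\]
So the reduced datum is that of the pair $(\uu',\chi)$.
\end{proof}

\begin{rem}\label{Rem:natural}
The choices made in these proofs do not involve $V$. Hence the isomorphisms are natural in $V$. They preserve the cohomological degree. If the data are homogeneous for the conformal weight and the charge, we choose $w$ and $x$ homogeneous, and these two gradings are preserved as well.
\end{rem}

\subsection{Change of gradings}\

Let $Z$ be a rational element commuting with $(e,h,f)$. For $t\in\mathbb Q$, put
\[ \textstyle S(t)=\frac h2+tZ,\qquad \uu_t=\g^{S(t)}_{\geq1/2},\qquad \mathfrak a_t=\g^f\cap\g^{S(t)}_{1/2}.\]
The subalgebra $\uu_t$ changes only at finitely many values of $t$, all of them rational. We write $\uu_{t\pm}$ for $\uu_{t\pm\epsilon}$ with small $\epsilon>0$.

\begin{lem}\label{Lem:wall}
Let $\chi\in\g^*$ be even and agree with $\chi_f$ on $\g^{S(t)}_{\geq1}$. Then
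\[ H(\uu_{t-}+\mathfrak a_t,\chi)\simeq H(\uu_t,\chi)\simeq H(\uu_{t+}+\mathfrak a_t,\chi).\]
\end{lem}

\begin{proof}
For $u,v\in\uu_t$ we have $\chi([u,v])=([f,u]|v)$. So the radical is $\rr=\g^{S(t)}_{>1/2}\oplus\mathfrak a_t$, and the pair is admissible. The form on $\uu_t/\rr$ pairs the charge $j$ with the charge $-j$. The images of $\uu_{t+}$ and $\uu_{t-}$ are the parts of charge $\geq0$ and $\leq0$, respectively, and these are coisotropic. Now apply Proposition \ref{Prop:exchange}.
\end{proof}

\begin{prop}\label{Prop:good}
Let $T$ be rational and let $f\in\g^T_{-1}$ be even, with $\g^f\cap\g^T_{\geq1/2}=0$. Then $H(\g^T_{\geq1/2},\chi_f)\simeq H_f(V)$.
\end{prop}

\begin{proof}
By the graded Jacobson-Morozov theorem, there is a triple $(e,h,f)$ with $h\in\g^T_0$ and $e\in\g^T_1$. Then $Z=T-\frac h2$ commutes with it. On $\g^f$, the eigenvalues of $\ad S(0)$ and $\ad S(1)$ are less than $\frac12$. Hence $\mathfrak a_t=0$ for $0\le t\le1$, and Lemma \ref{Lem:wall} connects $\uu_0$ with $\uu_1$.
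\end{proof}

\section{Inverse Hamiltonian reductions}

In this section, we follow a path of gradings along which exactly one element of $\g^f$ passes through the degree $\frac12$.

\begin{setup}\label{Setup:E}
Let $Z$ be a rational element commuting with $(e,h,f)$, and put $T=\frac h2+Z$. We assume the following.
\begin{enumerate}
\item The space $\g^f\cap\g^T_{>1/2}$ is spanned by a nonzero even element $E\in\g(i_0,j_0)$, where $i_0+j_0=1$.
\item An even element $f'\in\g(-i_0,-j_0)$ with $(f'|E)=-1$ is given, and $\tilde f=f+f'$ satisfies $\g^{\tilde f}\cap\g^T_{\geq1/2}=0$.
\end{enumerate}
We fix a cocharacter $J$ which commutes with $Z,e,h,f$ and satisfies $[J,E]=NE$ with $N>0$.
\end{setup}

Since $i_0\le0$, we have $j_0\geq1$. So a multiple of $Z$ can always serve as $J$. The following lemma gives a sufficient condition for (2) in terms of $\g^f$ alone.

\begin{lem}\label{Lem:Heis}
Assume (1), and suppose that the bracket $(\g^f\cap\g^T_{1/2})^{\otimes 2}\to\CC E$ is a nondegenerate pairing. Then (2) holds for every even $f'\in\g(-i_0,-j_0)$ with $(f'|E)=-1$.
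\end{lem}

\begin{proof}
The space $\g^{\tilde f}$ is graded by $T$. Suppose $0\neq a\in\g^{\tilde f}\cap\g^T_s$ with $s\geq\frac12$. Let $a'$ be its component of highest charge, say $j$. As $f'$ has negative charge, $a'\in\g^f$. For $v\in\g^f$ of charge $j_0-j$, we get
\[ 0=([f+f',a]\,|\,v)=([f',a']\,|\,v)=(f'|[a',v]).\]
For the other charges, $(f'|[a',v])$ vanishes trivially. If $s=\frac12$, this contradicts the nondegeneracy. If $s>\frac12$, then $a'$ is a multiple of $E$, and $v=Z$ gives a contradiction.
\end{proof}

If $i\le 0$ and $i+tj=\frac12$ for some $0\le t<1$, then $j>0$ and $i+j>\frac12$. So, in Setup \ref{Setup:E}, there is a unique $t_0\in(0,1)$ such that
\begin{equation}\label{Eqn:at}
\mathfrak a_{t_0}=\CC E,\qquad \mathfrak a_t=0\quad\text{for } 0\le t<1,\ t\neq t_0 .
\end{equation}
Put $\uu^-=\uu_{t_0-}$ and $\uu^+=\uu^-\oplus\CC E$.

\begin{prop}\label{Prop:cross}
There are an even class $\EE\in H^0(\uu^-,\chi_f)$ and a homomorphism
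\[ H(\uu^-,\chi_f)\to H(\uu^+,\chi_{\tilde f})\otimes\Pi,\qquad \EE\mapsto y^N .\]
The homomorphism takes values in the fixed subalgebra of an action of $\ZZ/N\ZZ$. As a map to that subalgebra, it is a localization at $\EE$.
\end{prop}

\begin{proof}
Let $A=C(\uu^+,\chi_f;V)$, with BRST element $Q$. Let $c\in A$ be the ghost of the functional which is $1$ on $E$ and $0$ on $\uu^-$. Note that $[\uu^+,\uu^+]\subset\uu^-$, and that $E$ lies in the radical $\rr$ of $(\uu^+,\chi_f)$. We consider three complexes, each given by a vertex superalgebra and a BRST element:
\[ C_1=(A\otimes\Sb,\ Q-c\beta),\qquad C_2=(A\otimes\Pi,\ Q-cy^N),\qquad C_3=(A,\ Q-c).\]

The complex $C_1$ belongs to the datum on $\uu^+$ with $P=(\uu^+/\rr)\oplus\CC\beta\oplus\CC\gamma$, where $\pi$ is the projection on $\uu^-$ and $\pi(E)=-\beta$. Lemma \ref{Lem:fix} with $I=\CC\gamma$ gives $H(C_1)\simeq H(\uu^-,\chi_f)$. We define $\EE$ to be the class of the cocycle $\beta$.

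The group $\ZZ/N\ZZ$ acts on the complex $C_2$ through $\Pi$, with fixed points $A\otimes\Pi^{(N)}$. By (\ref{Eqn:FMS}), this subcomplex is obtained from $C_1$ by inverting the operator $\beta_{(-1)}$, which commutes with the differential. Inverting an operator and taking the invariants of a finite group are both exact. Hence $H(C_1)\to H(C_2)^{\ZZ/N\ZZ}$ is a localization at $\EE$.

The functional $(f'|\,\cdot\,)$ is supported on $\g(i_0,j_0)$. This space has $S(t)$-degree less than $\frac12$ for $t<t_0$, so the functional vanishes on $\uu^-$. Its value at $E$ is $-1$. Therefore $C_3=C(\uu^+,\chi_{\tilde f};V)$.

It remains to compare $C_2$ with $C_3$. Lemma \ref{Lem:current}, with $S=S(t_0)$, gives a current $\hat J\in A$ with $[\hat J_\lambda Q]=0$. We also have $[\hat J_\lambda c]=-Nc$, and $\hat J$ satisfies the hypotheses of Proposition \ref{Prop:torus}. The corresponding gauge transformation $\Gamma$ commutes with $d_V$, fixes $Q$ and $y$, and sends $c$ to $cy^{-N}$. Thus
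\[ \Gamma(Q-cy^N)=Q-c ,\]
and $\Gamma$ is an isomorphism of complexes $C_2\to C_3\otimes\Pi$.
\end{proof}

\begin{thm}\label{Thm:general}
In Setup \ref{Setup:E}, there is a symplectic superspace $M$ with $\dim M=\dim(\g^f\cap\g^T_{1/2})$ such that the following hold at every level.
\begin{enumerate}
\item For every $\g$-algebra $V$, there are an even class $\EE\in H^0_f(V)$ and a degree preserving homomorphism, natural in $V$,
\[ \iota:H_f(V)\to H_{\tilde f}(V)\otimes F(M)\otimes\Pi,\qquad \iota(\EE)=y^N .\]
\item As a map to the fixed subalgebra of an action of $\ZZ/N\ZZ$, the homomorphism $\iota$ is a localization at $\EE$.
\item For $V=V^\kappa(\g)$, it is an embedding
\[ \WW^\kappa(\g,f)\hookrightarrow\WW^\kappa(\g,\tilde f)\otimes F(M)\otimes\Pi .\]
\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{Eqn:at}) and Lemma \ref{Lem:wall}, applied for $0\le t<t_0$, we have
\begin{equation}\label{Eqn:first}
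H_f(V)\simeq H(\uu^-,\chi_f).
\end{equation}
For $t<1$, the $S(t)$-degree of $\g(i_0,j_0)$ is less than $1$. So $\chi_{\tilde f}$ agrees with $\chi_f$ on $\g^{S(t)}_{\geq1}$. Since $E\in\uu_{t_0+}$, Lemma \ref{Lem:wall}, applied for $t_0\le t<1$, gives
\[ H(\uu^+,\chi_{\tilde f})\simeq H(\uu_{t_0+},\chi_{\tilde f})\simeq H(\uu_{1-},\chi_{\tilde f}).\]

By Setup \ref{Setup:E} (2), the form $\chi_{\tilde f}([\,,\,])$ is nondegenerate on $R=\g^T_{1/2}$. Write $R=R_-\oplus R_0\oplus R_+$ according to the sign of the charge. The image of $\uu_{1-}$ in $R$ is $L=R_-\oplus R_0$. Propositions \ref{Prop:exchange} and \ref{Prop:good} give
\[ H(\uu_{1-},\chi_{\tilde f})\simeq H_{\tilde f}(V)\otimes F(M),\qquad M=L^\perp/(L\cap L^\perp).\]
To compute $\dim M$, consider the other form $\chi_f([\,,\,])$ on $R$. It pairs opposite charges, and its radical $\g^f\cap R$ lies in $R_+$. The two forms agree on $L$, because $j_0>0$. Hence $L\cap L^\perp=R_-$ and
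\[ \dim M=\dim R_+-\dim R_-=\dim(\g^f\cap R).\]
Now (1) and (2) follow from Proposition \ref{Prop:cross} and Remark \ref{Rem:natural}.

Let $V=V^\kappa(\g)$. The complex $C_1$ is bigraded if $\beta$ is given the conformal weight and the charge of $E$. By Remark \ref{Rem:natural}, the isomorphism (\ref{Eqn:first}) preserves the bigrading. So both the conformal weight and the charge of $\EE\in\WW^\kappa(\g,f)$ equal $j_0$. Consider the difference between the conformal weight and the charge. It is $0$ on the generator $W_E$ of Theorem \ref{Thm:KW}. By Setup \ref{Setup:E} (1), it is at least $\frac12$ on all other generators, and $\partial$ raises it by $1$. Hence $\EE$ is a polynomial in $W_E$, and its charge shows that $\EE\in\CC W_E$. It is nonzero, since $\iota(\EE)=y^N\neq0$. Thus $\EE$ is an even free generator. If we put it first in the ordering of the PBW basis, we see that $\EE_{(-1)}$ is injective. Now (3) follows from (2).
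\end{proof}

\begin{ex}\label{Ex:osp}
Let $\g^\natural$ be the centralizer of $(e,h,f)$, and let $(e',h',f')$ be a nonzero even $\sll_2$-triple in $\g^\natural$. Suppose that the eigenvalues of $\ad h'$ on $\g$ are at most $2$, and that its $2$-eigenspace in $\g^\natural$ is $\CC e'$. Take $Z=\frac{h'}2$ and $E\in\CC e'$. Condition (1) of Setup \ref{Setup:E} is immediate, and (2) holds because $T$ defines the Dynkin grading of $f+f'$. So Theorem \ref{Thm:general} applies. There are two notable cases.
\begin{enumerate}
\item For $f=0$ and a minimal nilpotent element $f'$, we get an inverse reduction from the minimal W-superalgebra to $V^\kappa(\g)$, in every type.
\item Let $\g$ be orthogonal, symplectic or orthosymplectic, and let $f$ be arbitrary. We can take for $f'$ a long root vector of any factor $\mathfrak{sp}_{2l}$, or $\mathfrak{so}_l$ with $l\geq4$, of $\g^\natural_{\bar0}$. Indeed, $h'$ then has eigenvalues $0,\pm1$ on the defining representation. The Jordan type changes by $(r,r)\to(r+1,r-1)$ or by $(r,r,r,r)\to(r+1,r+1,r-1,r-1)$, respectively. Some moves of the first kind were treated in \cite{FKN}.
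\end{enumerate}
\end{ex}

\section{W-superalgebras of type A}

In this section, $\g=\gl(m|n)$. A Jordan type $\mu$ is a list of rows, each with a length $\mu_r$ and a parity. In other words, it is a pair of partitions of $m$ and $n$. We write $\mu\le\nu$ if both partitions of $\mu$ are dominated by those of $\nu$. This is the closure order on even nilpotent orbits.

Choose a basis $v_{r,i}$, $1\le i\le\mu_r$, of $\CC^{m|n}$, and put $v_{r,i}=0$ for $i>\mu_r$. Let $fv_{r,i}=v_{r,i+1}$, and complete $f$ to the standard triple, with $h$ diagonal. We write $H_\mu=H_f$ and $\WW^\kappa(\mu)=\WW^\kappa(\g,f)$. The centralizer $\g^f$ has a basis consisting of the maps
\begin{equation}\label{Eqn:basis}
\phi^s_{r'r}:v_{r,i}\mapsto v_{r',i+s},\qquad \max(0,\mu_{r'}-\mu_r)\le s<\mu_{r'},
\end{equation}
extended by zero on the other rows.

\subsection{Embeddings}\

Suppose two rows, which we label $1$ and $2$, have the same parity and $\mu_1\geq\mu_2\geq1$. A {\it move} replaces $(\mu_1,\mu_2)$ by $(\mu_1+1,\mu_2-1)$. It is well known that $\mu\le\nu$ if and only if $\nu$ is obtained from $\mu$ by a sequence of moves. A row $r\neq1,2$ is {\it intermediate} if $\mu_2\le\mu_r\le\mu_1$.

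\begin{prop}\label{Prop:move}
Let $\nu$ be obtained from $\mu$ by a move. Suppose there are $a$ intermediate rows with the parity of row $1$, and $b$ with the other parity. For every $\g$-algebra $V$, there is a natural degree preserving localization
\[ H_\mu(V)\to H_\nu(V)\otimes\Sb^{\otimes a}\otimes\Ef^{\otimes b}\otimes\Pi\]
at a class $\EE$, with $\EE\mapsto y$. It is injective for $V=V^\kappa(\g)$.
\end{prop}

\begin{proof}
Define $Tv_{r,i}=-(l_r+i)v_{r,i}$, where
\[ l_r=\begin{cases}1&\text{if } r=1\text{ or }\mu_r<\mu_2,\\ \frac12&\text{if } r\text{ is intermediate},\\ 0&\text{if } r=2\text{ or }\mu_r>\mu_1.\end{cases}\]
Then $Z=T-\frac h2$ is a rational scalar on each row, so it commutes with the triple. The $T$-degree of $\phi^s_{r'r}$ is $l_r-l_{r'}-s$. If it is positive, then $l_r>l_{r'}$ and $s=0$, and so $\mu_{r'}\le\mu_r$ by (\ref{Eqn:basis}). This leaves only $E=\phi^0_{21}$, of degree $1$, and the elements $\phi^0_{r1}$ and $\phi^0_{2r}$ with $r$ intermediate, of degree $\frac12$. The element $E$ is even, and
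\[ [\phi^0_{2r},\phi^0_{r'1}]=\delta_{rr'}E,\qquad [\phi^0_{2r},\phi^0_{2r'}]=[\phi^0_{r1},\phi^0_{r'1}]=0 \]
for intermediate $r,r'$. So Lemma \ref{Lem:Heis} applies.

Let $f'$ send $v_{2,1}$ to $\pm v_{1,1}$ and kill the other basis vectors, with the sign fixed by $(f'|E)=-1$. Then $\tilde f^{\,i}v_{2,1}=v_{2,i+1}\pm v_{1,i}$ for $i\geq1$. So $v_{2,1}$ generates a Jordan chain of length $\mu_1+1$, and $v_{2,2},\dots,v_{2,\mu_2}$ is a complementary chain in the span of the two rows. Hence $\tilde f$ has type $\nu$. Finally, the projection $J$ onto row $2$ is a cocharacter with $[J,E]=E$. The proposition is now Theorem \ref{Thm:general} with $N=1$.
\end{proof}

\begin{rem}\label{Rem:sl}
For $m\neq n$, the algebra $V^k(\sll(m|n))$ is a $\g$-algebra in which the identity matrix is sent to zero. Its reductions are the W-superalgebras of $\sll(m|n)$, and the proof of Theorem \ref{Thm:general} (3) applies to it without change. So all results of this section also hold for $\sll(m|n)$, and in particular for $\sll_n$.
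\end{rem}

We need some formal properties of $H_\mu$. For Lie algebras, part (2) of the next lemma is known (see \cite{Ar}).

\begin{lem}\label{Lem:formal} Let $\mu$ be any Jordan type.
\begin{enumerate}
\item $H_\mu$ takes quasi-isomorphisms of $\g$-algebras to isomorphisms.
\item If $V$ is concentrated in degree $0$, then so is $H_\mu(V)$. Surjections between such $\g$-algebras induce surjections.
\item If, moreover, $V$ is simple, then $H_\mu(V)$ is simple or zero.
\end{enumerate}
\end{lem}

\begin{proof}
All three statements are trivial for $f=0$, and we proceed by induction along moves $\mu\to\nu$. Inverting an operator preserves bijections, surjections and vanishing in a given degree. Tensoring with a nonzero vector space reflects these properties. So (1) and (2) follow from Proposition \ref{Prop:move}.

For (3), let $\mathcal J$ be a nonzero ideal of $H_\nu(V)$, and let $\mathcal J'$ be its tensor product with the free fields. A high power of $y_{(-1)}$ moves a nonzero element of $\mathcal J'$ to a nonzero element of the image of $H_\mu(V)$. So the preimage of $\mathcal J'$ is a nonzero ideal of $H_\mu(V)$. By induction it contains the vacuum, and hence so does $\mathcal J$.
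\end{proof}

Let $L_\kappa(\g)$ be the simple graded quotient of $V^\kappa(\g)$. By Lemma \ref{Lem:formal}, $H_\mu(L_\kappa(\g))$ is either zero or the simple graded quotient $\WW_\kappa(\mu)$ of $\WW^\kappa(\mu)$.

\begin{thm}\label{Thm:main}
Let $\kappa$ be any level of $\gl(m|n)$, and let $\mu\le\nu$ be the Jordan types of $f$ and $\tilde f$. Join them by $l$ moves, and define $a$ and $b$ by
\[ \dim\g^f-\dim\g^{\tilde f}=(\,2l+2a\,|\,2b\,).\]
Put $\mathcal F=\Sb^{\otimes a}\otimes\Ef^{\otimes b}\otimes\Pi^{\otimes l}$.
\begin{enumerate}
\item There is an embedding $\WW^\kappa(\mu)\hookrightarrow\WW^\kappa(\nu)\otimes\mathcal F$ which is a composition of $l$ localizations.
\item If $H_\nu(L_\kappa(\g))\neq0$, it induces an embedding $\WW_\kappa(\mu)\hookrightarrow\WW_\kappa(\nu)\otimes\mathcal F$ of the simple quotients.
\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{Eqn:basis}), an ordered pair of rows contributes $\min(\mu_r,\mu_{r'})$ basis elements of $\g^f$. So a move removes two even elements, and two more elements for each intermediate row. The latter are even exactly when that row has the parity of row $1$. Thus (1) follows by composing the maps of Proposition \ref{Prop:move}. By naturality, the composition descends to $H_\mu(L_\kappa(\g))\to H_\nu(L_\kappa(\g))\otimes\mathcal F$. This map preserves the vacuum. If the target is nonzero, then the source is nonzero, hence simple, and the map is injective.
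\end{proof}

\subsection{Reductions by stages}\

\begin{thm}\label{Thm:stages}
Let $\kappa$ be any level, and let $\nu$ be obtained from $\mu$ by a move with $q$ intermediate rows. There are elements $\EE_0,\dots,\EE_q\in\WW^\kappa(\mu)$, all of whose mutual $\lambda$-brackets vanish, such that
\[ \textstyle \WW^\kappa(\nu)\simeq H\Big(\WW^\kappa(\mu)\otimes\Lambda,\ \big(c^0(\EE_0-1)+\sum_{r=1}^qc^r\EE_r\big)_{(0)}\Big),\]
where $\Lambda$ is generated by the corresponding ghosts $b_r,c^r$. Consequently, $\WW^\kappa(\nu)$ is an iterated BRST reduction of $\WW^\kappa(\mu)$ whenever $\mu\le\nu$.
\end{thm}

\begin{proof}
Put $F=\Sb^{\otimes a}\otimes\Ef^{\otimes b}$, and denote its $q=a+b$ pairs of generators by $\beta_r,\gamma_r$. By Proposition \ref{Prop:move}, we may regard $\WW^\kappa(\mu)$ as a subalgebra of its localization $\WW^\kappa(\nu)\otimes F\otimes\Pi$. It contains $\EE_0=y$, and it contains all $\EE_r=y^s\gamma_r$ if $s$ is large.

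Let $Y$ be the cokernel of this inclusion. On the complex $Y\otimes\Lambda$, the operator $y_{(-1)}-1=[d,(b_0)_{(-1)}]$ is homotopic to zero. It is also invertible, since $y_{(-1)}$ is locally nilpotent on $Y$. So $Y\otimes\Lambda$ is acyclic, and the cohomology in question is $\WW^\kappa(\nu)\otimes H(F\otimes\Pi\otimes\Lambda)$.

Apply Proposition \ref{Prop:torus} to the quadratic current of $F$ for which each $\gamma_r$ has eigenvalue $-s$. The gauge transformation fixes $y$ and turns $y^s\gamma_r$ into $\gamma_r$. By the argument of the previous paragraph, we may then replace $\Pi$ by $\Sb$. The constraints become $\beta-1,\gamma_1,\dots,\gamma_q$. After the automorphism $\beta\mapsto\beta+1$, the complex is a Koszul complex, and its cohomology is $\CC$.
\end{proof}

We turn to hook reductions. Order the rows so that $\mu_1\geq\mu_2\geq\cdots$, regardless of their parities. Let $U'$ be the span of the rows $r\geq2$, let $\g'=\gl(U')$, and let $\mu'=(\mu_2,\mu_3,\dots)$.

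Place $v_{1,i}$ in column $i$, and all the basis vectors of $U'$ in column $1$. Let $\n_1$ be spanned by the matrix units which lower the column. By (\ref{Eqn:basis}) and Proposition \ref{Prop:good},
\[ H_{[\mu_1]}(V):=H(\n_1,\chi_f;V)\]
is the reduction of $V$ for the hook $(\mu_1,1,\dots,1)$. By Lemma \ref{Lem:current}, the elements $\hat a=a+a^{\mathrm{gh}}$, $a\in\g'$, are cocycles. They are currents of level $\kappa(a,a')+\operatorname{str}_{\n_1}(\ad a\,\ad a')$, and their action is integrable on both $V$ and $\Lambda(\n_1)$. So $C(\n_1,\chi_f;V)$ and $H_{[\mu_1]}(V)$ are $\g'$-algebras, and the construction can be repeated.

\begin{lem}\label{Lem:hook}
Let $\n'\subset\g'$ be spanned by the matrix units $v_{r,j}\mapsto v_{r',j'}$ with $j>j'$. Then $H(\n_1\oplus\n',\chi_f)\simeq H_\mu(V)$.
\end{lem}

\begin{proof}
Let $\sigma:\{1,\dots,\mu_1\}\to\frac12\ZZ$ be weakly increasing. Place $v_{1,i}$ in column $i$, and $v_{r,j}$ in column $\sigma(j)$ for $r\geq2$. Define a strict partial order on the basis as follows. Two vectors of $U'$ are compared by their second indices. Any other two vectors are compared by their columns. Let $\vv_\sigma$ be spanned by the matrix units $v\mapsto w$ with $v\succ w$. It is a subalgebra. It is positively graded if we shift $v_{r,j}$, $r\geq 2$, to the position $\sigma(j)+\epsilon j$ for small $\epsilon>0$.

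For $\sigma\equiv1$, we get $\vv_\sigma=\n_1\oplus\n'$. For $\sigma(j)=j$, we get $H(\vv_\sigma,\chi_f)\simeq H_\mu(V)$, by (\ref{Eqn:basis}) and Proposition \ref{Prop:good}. Both functions belong to the set of those $\sigma$ with $\sigma(1)=1$ and $\sigma(j+1)-\sigma(j)\in\{0,1\}$. Let $\sigma$ be in this set and different from the identity. Let $k$ be the largest index with $\sigma(k)=\sigma(k-1)$, and put $s=\sigma(k)<k$. Define $\sigma'$ and $\tau$ by changing the value at $k$ to $s+1$ and to $s+\frac12$, respectively. Then $\sigma'$ is again in the set. By induction, it suffices to show that $H(\vv_\sigma,\chi_f)\simeq H(\vv_{\sigma'},\chi_f)$.

For the rows $r\geq2$ with $\mu_r\geq k$, consider the matrix units
\[ \xi_r:v_{1,s+1}\mapsto v_{r,k},\qquad \eta_r:v_{r,k}\mapsto v_{1,s}.\]
Let $\rr$ be spanned by all other matrix units of $\vv_\tau$. Then $\vv_\sigma=\rr\oplus\langle\xi_r\rangle$ and $\vv_{\sigma'}=\rr\oplus\langle\eta_r\rangle$. We work with the order defined by $\tau$. The functional $\chi_f$ is nonzero exactly on the matrix units $v_{r,j+1}\mapsto v_{r,j}$. A basis vector lies strictly between the two ends of such a unit only for $v_{1,s+1}\mapsto v_{1,s}$, and the vectors in between are the $v_{r,k}$, $r\geq2$. Hence $\chi_f([\,,\,])$ pairs each $\xi_r$ with $\eta_r$, and has no other nonzero values on matrix units. So its radical is $\rr$.

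No basis vector lies strictly between the two ends of $\xi_r$ or of $\eta_r$, since $\tau(j)\le s$ for $j<k$ and $\tau(j)\geq s+1$ for $j>k$. Hence $[\vv_\tau,\vv_\tau]\subset\rr$, and $(\vv_\tau,\chi_f)$ is admissible. Both $\vv_\sigma/\rr$ and $\vv_{\sigma'}/\rr$ are Lagrangian, and Proposition \ref{Prop:exchange} finishes the proof.
\end{proof}

\begin{thm}\label{Thm:hook}
Let $\mu$ have rows $\mu_1\geq\dots\geq\mu_l$, and let $V$ be a $\gl(m|n)$-algebra of any level which is concentrated in degree $0$. Then
\[ H_\mu(V)\simeq H_{[\mu_l]}\cdots H_{[\mu_2]}H_{[\mu_1]}(V).\]
In particular, $\WW^\kappa(\mu)$ is obtained from $V^\kappa(\g)$ by successive hook reductions.
\end{thm}

\begin{proof}
Let $C=C(\n_1,\chi_f;V)$ and $V'=H_{[\mu_1]}(V)$. By Lemma \ref{Lem:formal} (2), $V'$ is concentrated in degree $0$. Let $C_{\le0}\subset C$ be the sum of the negative degrees and of the cocycles of degree $0$. It is a subalgebra which contains the currents $\hat a$. The maps $C\leftarrow C_{\le0}\to V'$ are quasi-isomorphisms of $\g'$-algebras. By Lemma \ref{Lem:formal} (1) and Proposition \ref{Prop:good},
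\[ H_{\mu'}(V')\simeq H_{\mu'}(C)\simeq H(\n',\chi_f;C).\]
The element (\ref{Eqn:Q}) of the semidirect product $\n_1\oplus\n'$ is the sum of that of $\n_1$ and that of $\n'$, the latter being formed with the currents $\hat a$. So $C(\n',\chi_f;C)=C(\n_1\oplus\n',\chi_f;V)$, and Lemma \ref{Lem:hook} gives $H_{\mu'}(V')\simeq H_\mu(V)$. The theorem follows by induction on $l$, applied to $V'$.
\end{proof}

\begin{ex}
Let $\g=\gl(6|3)$. Let $\mu$ have even rows $(4,2)$ and one odd row of length $3$. The odd row is intermediate for the move $(4,2)\to(5,1)$. So, at every level,
\[ \WW^\kappa(4,2\,|\,3)[\EE^{-1}]\simeq\WW^\kappa(5,1\,|\,3)\otimes\Ef\otimes\Pi .\]
Here $\EE$ is a free generator of conformal weight $2$. The two W-superalgebras have $(13|10)$ and $(11|8)$ free generators, respectively.
\end{ex}

\begin{ex}\label{Ex:adm}
Let $k=-n+u/v$ be an admissible level of $\sll_n$, that is, $u\geq n$ and $v\geq1$ are coprime. By \cite{Ar}, $H_\nu(L_k(\sll_n))\neq0$ if and only if all parts of $\nu$ are at most $v$. For such $\nu$ and all $\mu\le\nu$, Theorem \ref{Thm:main} and Remark \ref{Rem:sl} give an embedding of simple vertex algebras
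\[ \WW_k(\sll_n,\mu)\hookrightarrow\WW_k(\sll_n,\nu)\otimes\Sb^{\otimes a}\otimes\Pi^{\otimes l}.\]
The largest such partition is $\nu=(v,\dots,v,s)$ with $0\le s<v$, and $\WW_k(\sll_n,\nu)$ is then rational by \cite{AE}. Taking $\mu=(1^n)$, we obtain a realization of $L_k(\sll_n)$ in the tensor product of this rational W-algebra and free fields. For $n=2$ and $v\geq 2$, this is a realization of the form found in \cite{Ad}.
\end{ex}

\begin{thebibliography}{00}

\bibitem{Ad} D. Adamovi\'c, {\em Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$}, Comm. Math. Phys. 366 (2019).

\bibitem{ACG} D. Adamovi\'c, T. Creutzig, N. Genra, {\em Relaxed and logarithmic modules of $\widehat{\mathfrak{sl}_3}$}, Math. Ann. 389 (2024).

\bibitem{AKR} D. Adamovi\'c, K. Kawasetsu, D. Ridout, {\em A realisation of the Bershadsky-Polyakov algebras and their relaxed modules}, Lett. Math. Phys. 111 (2021).

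\bibitem{Ar} T. Arakawa, {\em Associated varieties of modules over Kac-Moody algebras and $C_2$-cofiniteness of W-algebras}, Int. Math. Res. Not. (2015).

\bibitem{AE} T. Arakawa, J. van Ekeren, {\em Rationality and fusion rules of exceptional W-algebras}, J. Eur. Math. Soc. 25 (2023).

\bibitem{AKM} T. Arakawa, T. Kuwabara, F. Malikov, {\em Localization of affine W-algebras}, Comm. Math. Phys. 335 (2015).

\bibitem{BG} J. Brundan, S. Goodwin, {\em Good grading polytopes}, Proc. London Math. Soc. 94 (2007).

\bibitem{BN} D. Butson, S. Nair, {\em Inverse Hamiltonian reduction for affine W-algebras in type A}, arXiv:2508.18248.

\bibitem{CFLN} T. Creutzig, J. Fasquel, A. Linshaw, S. Nakatsuka, {\em On the structure of W-algebras in type A}, Jpn. J. Math. 20 (2025).

\bibitem{FFFN} J. Fasquel, Z. Fehily, E. Fursman, S. Nakatsuka, {\em Connecting affine W-algebras: a case study on $\mathfrak{sl}_4$}, arXiv:2408.13785.

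\bibitem{FKN} J. Fasquel, V. Kovalchuk, S. Nakatsuka, {\em On Virasoro-type reductions and inverse Hamiltonian reductions for W-algebras and $W_\infty$-algebras}, arXiv:2411.10694.

\bibitem{Fe1} Z. Fehily, {\em Subregular W-algebras of type A}, Commun. Contemp. Math. 25 (2023).

\bibitem{Fe2} Z. Fehily, {\em Inverse reduction for hook-type W-algebras}, Comm. Math. Phys. 405 (2024).

\bibitem{FF} B. Feigin, E. Frenkel, {\em Quantization of the Drinfeld-Sokolov reduction}, Phys. Lett. B 246 (1990).

\bibitem{FLM} I. Frenkel, J. Lepowsky, A. Meurman, Vertex operator algebras and the Monster, Academic Press, 1988.

\bibitem{FMS} D. Friedan, E. Martinec, S. Shenker, {\em Conformal invariance, supersymmetry and string theory}, Nucl. Phys. B 271 (1986).

\bibitem{GG} W. L. Gan, V. Ginzburg, {\em Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).

\bibitem{GJ} N. Genra, T. Juillard, {\em Reduction by stages for affine W-algebras}, arXiv:2501.04501.

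\bibitem{GRS} D. Ginzburg, S. Rallis, D. Soudry, The descent map from automorphic representations of $GL(n)$ to classical groups, World Scientific, 2011.

\bibitem{GGS} R. Gomez, D. Gourevitch, S. Sahi, {\em Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

\bibitem{K} V. G. Kac, Vertex algebras for beginners, 2nd ed., University Lecture Series 10, AMS, 1998.

\bibitem{KRW} V. G. Kac, S.-S. Roan, M. Wakimoto, {\em Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).

\bibitem{KW} V. G. Kac, M. Wakimoto, {\em Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004); corrigendum, Adv. Math. 193 (2005).

\bibitem{Li} H. Li, {\em The physics superselection principle in vertex operator algebra theory}, J. Algebra 196 (1997).

\bibitem{MR} J. O. Madsen, E. Ragoucy, {\em Secondary quantum Hamiltonian reductions}, Comm. Math. Phys. 185 (1997).

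\bibitem{MSV} F. Malikov, V. Schechtman, A. Vaintrob, {\em Chiral de Rham complex}, Comm. Math. Phys. 204 (1999).

\bibitem{Mo} S. Morgan, {\em Quantum Hamiltonian reduction of W-algebras and category $\mathcal O$}, Ph.D. thesis, University of Toronto, 2014.

\bibitem{Se} A. Semikhatov, {\em Inverting the Hamiltonian reduction in string theory}, arXiv:hep-th/9410109.

\bibitem{Suh} U. R. Suh, {\em Classical affine W-superalgebras via generalized Drinfeld-Sokolov reductions and related integrable systems}, Comm. Math. Phys. 358 (2018).

\end{thebibliography}

\end{document}
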